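# Green–Lazarsfeld sets of rigid analytic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth proper rigid analytic space over a finite extension of $\mathbb Q_p$, with a morphism to an abeloid variety $A$. The line bundles in the dual of $A$ at which a twisted Hodge number of $X$ jumps are shown to form a finite union of translates of abeloid subvarieties. These obey the codimension bounds of the generic vanishing theorem. No algebraicity or Kähler type hypothesis is needed. The translates contain torsion points for all $X$ precisely when $A$ has potentially good reduction. As applications, a space of Kodaira dimension zero maps onto its Albanese variety, while Iitaka's inequality fails for rigid threefolds.

&nbsp;

Let $K$ be a finite extension of $\mathbb Q_p$, and let $X$ be a smooth proper geometrically connected rigid space of dimension $n$ over $K$. Fix a morphism $f:X\to A$ to an abeloid variety, that is, a smooth proper connected rigid group. The basic example is the Albanese map of Hansen and Li [HL]. Neither $X$ nor $A$ need be algebraic. Multiplication by $N$ on $A$ pulls back to an étale cover $X_N$ of $X$. We will show that the Hodge numbers of $X_N$ are polynomials in $N$ with periodic coefficients, and that $f(X)$ is a translate of a subgroup if $X$ has Kodaira dimension zero.

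Both facts come from a $p$-adic version of the theory of Green and Lazarsfeld. We enlarge $K$ whenever convenient, and take points, subvarieties and cohomology over $C=\mathbb C_p$. The dual abeloid variety $\hat A$ parametrizes the translation invariant line bundles on $A$ [BL]. For $0\le i,j\le n$ and $m\ge1$, put
$$S^{ij}_m=\{L\in\hat A\mid \dim H^j(X,\Omega^i_X\otimes f^*L)\ge m\}.$$
This is a closed analytic subset defined over $K$, so it has finitely many irreducible components.

**Theorem 1.** *Every component of $S^{ij}_m$ is a translate of an abeloid subvariety of $\hat A$.*

An abeloid subvariety $B\subseteq A$ gives an exact sequence $0\to\widehat{A/B}\to\hat A\to\hat B\to0$. A component $W$ is thus a translate of $\widehat{A/B}$, where $\dim B=\operatorname{codim}W$. Write $f_W:X\to A/B$ for the induced map. For a proper map $h$ with source $X$, let $X_r(h)$ be the closed set of points at which the fiber of $h$ has dimension at least $r$, and put
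$$\delta_i(h)=\max\{\dim X_r(h)+r-n\mid r\ge0,\ \dim X_r(h)\ge i\}.$$
Then $\delta_n(h)=n-\dim h(X)$, and $\delta_0(h)$ is the defect of semismallness.

**Theorem 2.** *If $W$ is a component of $S^{ij}_m$, then*
$$i+j-n\ \le\ \delta_i(f_W)\ \le\ \delta_i(f)+\operatorname{codim}W.$$

**Corollary (generic vanishing).** *If $W$ is a component of $\{L\mid H^j(X,f^*L)\ne0\}$, then $\dim f_W(X)\le j$ and $\operatorname{codim}W\ge\dim f(X)-j$.*

*Proof.* By Serre duality, $-W$ is a component of $S_1^{n,n-j}$. ∎

To describe the translations, recall that $A=G/\Lambda$, where $G$ is an extension of an abeloid variety $A_0$ with good reduction by a split torus, and $\Lambda\subset G(K)$ is a lattice [Lü]. The lattice is zero exactly when $A$ has potentially good reduction. A homomorphism $\mu:\Lambda\to\overline{\mathbb Z}_p^{\,*}$ is the monodromy of a flat line bundle $L_\mu\in\hat A$. Call a point of $\hat A$ *special* if it is the product of some $L_\mu$ and a torsion point.

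**Theorem 3.** (a) *Every component of $S^{ij}_m$ contains a special point. In particular, it contains a torsion point if $A$ has potentially good reduction.*

(b) *If $A$ does not have potentially good reduction, there is a smooth proper map $X\to A$ of relative dimension two for which $S_1^{n0}$ is a single point of infinite order.*

For compact Kähler manifolds, generic vanishing and linearity are theorems of Green and Lazarsfeld [GL1], [GL2], and Arapura [Ar] proved linearity for local systems. The translates there always contain torsion points, by Simpson [Si] and Wang [W]. The codimension bound with $\delta_0$ in place of $\delta_i$ is due to Popa and Schnell [PS] for projective varieties.

To our knowledge, these questions were open for nonalgebraic rigid spaces. Scholze [Sz] proved Hodge–de Rham degeneration for them, but other classical tools are missing. Hodge symmetry fails even for spaces with projective reduction [Pe]. The decomposition theorem holds for projective morphisms [Y], but not for the elliptic fibration of a Hopf surface.

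When $X$ has projective reduction, the dual of its Albanese variety is all of $\operatorname{Pic}^0(X)$ [HL]. In general one must restrict to the proper part of the Picard variety, as we have done. On a Hopf surface, the line bundles with a section form an infinite discrete subset of $\operatorname{Pic}^0=\mathbb G_m$.

**Corollary.** *The Hodge numbers of $X_N$ are polynomials in $N$ with periodic coefficients.*

*Proof.* We have $h^{ij}(X_N)=\sum_{m\ge1}\#(S_m^{ij}\cap\hat A[N])$, and only finitely many $S_m^{ij}$ are nonempty. By Theorem 1 and inclusion-exclusion, it suffices to count the $N$-torsion points on a translate of an abeloid subvariety $W_0$. There are $N^{2\dim W_0}$ if $N$ kills the class of the translate in $\hat A/W_0$, and none otherwise. ∎

We will study the sets $S_m^{ij}$ through characters of the étale fundamental group. The group $\pi_1(A)=\varprojlim A[N]$ is free of rank $2\dim A$ over $\hat{\mathbb Z}$, and the cohomology of a local system on $A$ is the cohomology of this group (see [HMW, §2]). In particular, a nontrivial character has no cohomology. Let $\operatorname{Ch}(A)$ be the group of continuous characters $\pi_1(A)\to\overline{\mathbb Q}_p^{\,*}$. We use the same letter for a character, its local system, and the pullbacks of that local system.

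A *linear subset* of $\operatorname{Ch}(A)$ is a set
$$\Gamma(B,\psi)=\{\chi\mid \chi|_{\pi_1(B)}=\psi\},$$
where $B\subseteq A$ is an abeloid subvariety and $\psi\in\operatorname{Ch}(B)$. It is a coset of $\operatorname{Ch}(A/B)$. A set is *thin* if it lies in a finite union of linear subsets with $B\neq0$. Counting characters killed by $N$ shows that the torsion characters do not form a thin set.

The intersection of two linear subsets is a finite union of linear subsets, because $\pi_1(B)+\pi_1(B')$ has finite index in $\pi_1(B+B')$. Since $\operatorname{Ch}(A/B)$ is not thin in itself, a linear subset contained in a finite union of linear subsets lies in one of them.

By a constructible sheaf we mean a Zariski-constructible sheaf with coefficients in a finite extension $E$ of $\mathbb Q_p$, which is enlarged as needed. We use the following facts.

- Constructible complexes are stable under proper direct image, satisfy proper base change and GAGA, and carry a self-dual perverse $t$-structure [BH].
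- Proper direct image commutes with Verdier duality, and smooth proper direct images of local systems are local systems [LRZ].
- On a smooth space, a local system extends across a closed subset of codimension at least two, by [Han, Theorem 1.6] and Zariski–Nagata purity.

Put $h^k(\mathcal F,\chi)=\dim H^k(A,\mathcal F\otimes\chi)$ and $\Sigma^k_m(\mathcal F)=\{\chi\mid h^k(\mathcal F,\chi)\ge m\}$.

**Theorem 4.** *Let $\mathcal F$ be a bounded constructible complex on an abeloid variety $A$ over $C$.*

(a) *If $\dim\operatorname{supp}\mathcal H^b(\mathcal F)\le c-b$ for all $b$, then $h^k(\mathcal F,\chi)=0$ for $k>c$ and $\chi$ outside a thin set.*

(b) *Each $\Sigma_m^k(\mathcal F)$ is a finite union of linear subsets.*

For complex abelian varieties and complex coefficients, these statements are theorems of Krämer and Weissauer [KW] and Schnell [Sc, Theorems 2.2 and 4.1]. They hold for algebraic $A$ by GAGA, after choosing an isomorphism $C\cong\mathbb C$ and an embedding $\overline{\mathbb Q}_p\subset\mathbb C$. For abeloid varieties, Bhatt [Bh] points out that perfectoid methods give vanishing in the limit over a tower of isogenies. We need the shape of the exceptional set, which we will find by a different argument.

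Before proving Theorem 4, we relate it to coherent cohomology. This requires characters with values in $C^*$. Each is uniquely a product $\chi'\eta$, where $\chi'$ has finite order prime to $p$ and $\eta$ maps the Tate module $T_pA$ to $1+\mathfrak m_C$. For fixed $\chi'$, these form an open polydisc.

We interpolate cohomology over this polydisc as in [GaL]. Let $R=\mathcal O_E[[T_pA]]$, a regular local ring with maximal ideal $\mathfrak m$ and residue field $\mathbb F$. The product of $\chi'$ and the tautological character defines a rank one sheaf $\mathbb L$ of $R$-modules. Choose an $\mathcal O_E$-model $\mathcal F_0$ of $\mathcal F$, and put
$$P=R\varprojlim_a R\Gamma(A,\mathcal F_0\otimes^L\mathbb L/\mathfrak m^a).$$
This complex is derived $\mathfrak m$-complete, and $P\otimes_R^L\mathbb F=R\Gamma(A,\mathcal F_0\otimes^L\mathbb L/\mathfrak m)$ has finite total dimension. Hence $P$ is perfect. If $\eta$ has algebraic values, the specialization of $P$ at $\eta$ computes the cohomology of $\mathcal F_0\otimes\chi'\eta$, as one checks modulo a uniformizer. We can therefore define
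$$h^k(\mathcal F,\chi'\eta)=\dim H^k(P\otimes^L_{R,\eta}C)$$
for every $\eta$. The locus $h^k\ge m$ is a closed analytic subset of the polydisc defined over $E$, so it is determined by its $\overline{\mathbb Q}_p$-points. Thus Theorem 4(b) implies the same statement for $C$-valued characters, with the same pairs $(B,\psi)$.

Let $\nu$ be the projection from the pro-étale site to the étale site, and $\hat{\mathcal O}$ the completed structure sheaf. By work of Heuer [He1], [He2], recalled in [HMW, §2], the map $\chi\mapsto\chi\otimes\hat{\mathcal O}$ identifies $C$-valued characters with the invertible $\hat{\mathcal O}$-modules that are trivial on the universal pro-finite-étale cover. Moreover, $\nu^*L$ is such a module when $L\in\hat A$ is topologically torsion.

Every point of $\hat A(C)$ is topologically torsion. Indeed, $C$ has value group $\mathbb Q$ and residue field $\overline{\mathbb F}_p$, so the uniformization of $\hat A$ shows that some multiple of the point lies in the formal group. We obtain a homomorphism $\alpha$ from $\hat A$ to the $C$-valued characters, characterized by
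$$\alpha(L)\otimes\hat{\mathcal O}\cong\nu^*L.$$
This construction goes back to Deninger and Werner [DW]. The map $\alpha$ is functorial in $A$, and it is injective because $\nu_*\nu^*L=L$. It is bijective on torsion points by counting, and $\alpha(L_\mu)=\mu$, viewed as a character through $\pi_1(A)\to\Lambda\otimes\hat{\mathbb Z}$.

**Proposition.** *If $L\in\hat A$ and $\chi=\alpha(L)$, then*
$$h^k(Rf_*E,\chi)=\sum_{i+j=k}\dim H^j(X,\Omega_X^i\otimes f^*L).$$
*If $L$ is special, then after enlarging $K$ there is a Galois equivariant isomorphism*
$$H^k(X,\chi)\otimes_EC\cong\bigoplus_{i+j=k}H^j(X,\Omega^i_X\otimes f^*L)(-i),$$
*in which the $i$th summand is a sum of copies of $C(-i)$.*

*Proof.* Take $\mathcal F_0=Rf_*\mathcal O_E$, so that $P=R\varprojlim R\Gamma(X,\mathbb L/\mathfrak m^a)$. Write $\chi=\chi'\eta$. The homomorphism $\eta:R\to\mathcal O_C$ induces a map of derived $p$-complete complexes
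$$P\otimes^L_R\mathcal O_C\to R\Gamma(X_{\text{proét}},\chi\otimes\hat{\mathcal O}^+).$$
Let $\varpi$ generate the ideal $\eta(\mathfrak m)\mathcal O_C$, which contains $p$. Modulo $\varpi$, the map becomes
$$R\Gamma(X,\mathbb L/\mathfrak m)\otimes_{\mathbb F}\mathcal O_C/\varpi\to R\Gamma(X,\mathbb L/\mathfrak m\otimes_{\mathbb F}\mathcal O^+/\varpi).$$
This is an almost isomorphism by the primitive comparison theorem [Sz, Theorem 5.1]. By completeness the original map is one too, and so
$$P\otimes^L_RC\cong R\Gamma(X_{\text{proét}},\nu^*f^*L).$$
Since $X$ is defined over $K$, the graded Poincaré lemma ([Sz, §6], [LZ, Theorem 2.1]) gives an equivariant isomorphism
$$R\nu_*\hat{\mathcal O}\cong\bigoplus_i\Omega_X^i(-i)[-i]$$
in the derived category of $\mathcal O_X$-modules. The first assertion follows from the projection formula.

If $L$ is special, both $\chi$ and $L$ arise by descent from a character of the deck group of the covering $G\xrightarrow{N}G\to A$, for some $N$. Enlarge $K$ so that it contains $E$ and the deck transformations are rational. Then $\chi$, $L$ and the isomorphism $\chi\otimes_E\hat{\mathcal O}\cong\nu^*L$ are defined over $K$, so the resulting isomorphism on cohomology is equivariant. ∎

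*Proof of Theorem 1, assuming Theorem 4.* We first pass from a single Hodge number to the total degree, using the argument of [Ar]. Let $W$ be a component of $S_m^{ij}$ and put $k=i+j$. Let $m_a$ be the generic value on $W$ of $\dim H^{k-a}(X,\Omega_X^a\otimes f^*L)$, and put $M=\sum m_a$. By the Proposition,
$$S=\alpha^{-1}\big(\Sigma^k_M(Rf_*E)\big)$$
is a closed analytic set containing $W$. On a component $W'\supseteq W$ of $S$, the generic values are at most $m_a$ and have sum at least $M$. They therefore equal $m_a$. Hence $W'\subseteq S_m^{ij}$, and $W'=W$.

By Theorem 4(b), $S$ is the union of the sets $\alpha^{-1}(\Gamma(B,\psi))$, where $\Gamma(B,\psi)$ runs over the finitely many maximal linear subsets of $\Sigma^k_M(Rf_*E)$. Since $\alpha$ is functorial and is injective on $\hat B$, each of these sets is empty or is a fiber of $\hat A\to\hat B$. So $W$ is one of these fibers. ∎

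Theorem 4 rests on two lemmas about subvarieties. The first is the analogue of a theorem of Ueno [U] on complex tori, which Wang [W] also used to reach the nonalgebraic case. We prove it with higher Gauss maps, as in [Ab]. An *abelian subvariety* means an algebraic abeloid subvariety.

**Lemma 1.** *An irreducible closed subset $Z\subseteq A$ with finite stabilizer lies in a translate of an abelian subvariety.*

*Proof.* A sum of abelian subvarieties is a quotient of their product, so there is a largest one, $A^{\rm alg}$. A map from a smooth proper connected curve to $A$ factors, up to translation, through the Jacobian [HL, Proposition 4.3]. Its image therefore lies in a coset of $A^{\rm alg}$.

For a smooth point $z\in Z$, let $\gamma_a(z)$ be the $a$th infinitesimal neighborhood of $0$ in $Z-z$. This is a point of a Grassmannian $\mathrm{Gr}$ of quotients of $\mathcal O_{A,0}/\mathfrak m_0^{a+1}$. The graph of $\gamma_a$ is dense and Zariski open in a closed subvariety $Z_a\subseteq Z\times\mathrm{Gr}$, namely a component of the Grassmannian of quotients of the sheaf of principal parts of $Z$.

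Fix a smooth point $z$. The fibers of the $\gamma_a$ through $z$ decrease with $a$. A point $z'$ lying in all of them satisfies $Z-z'=Z-z$, by irreducibility, so there are finitely many such points. On an affinoid neighborhood of $z$ the sequence of fibers stabilizes. Thus $z$ is isolated in its fiber for large $a$. Since the characteristic is zero, $\gamma_a$ is then an immersion on a nonempty open set.

At a point of this set, any tangent line to $Z$ is cut out by a linear section of $\mathrm{Gr}$ transverse to $\gamma_a$. The component through that point of its preimage in $Z_a$ is a proper curve with the given tangent. So the tangent space of $Z$ lies in $\operatorname{Lie}A^{\rm alg}$. The map $Z\to A/A^{\rm alg}$ has zero differential on a nonempty open set, and is therefore constant. ∎

**Lemma 2.** *Let $Z\subseteq A$ be closed and irreducible, and let $D\subset Z$ be closed of pure codimension one, or empty. Either $Z$ lies in a translate of an abelian subvariety, or some nonzero abeloid subvariety stabilizes both $Z$ and $D$.*

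*Proof.* Suppose the second alternative fails. We may assume that $Z$ contains $0$ and lies in no smaller abeloid subvariety than $A$. We must show that $A$ is algebraic. Let $B$ be the identity component of the stabilizer of $Z$. Lemma 1, applied to $Z/B$, shows that $A/B$ is algebraic.

Let $D_1,\dots,D_t$ be the components of $D$ that are not stable under $B$. Then $D_k+B=Z$, so the identity component $B_k$ of the stabilizer of $D_k$ lies in $B$. By our supposition, the map $A\to A/B\times\prod A/B_k$ is finite. It suffices to show that each $A/B_k$ is algebraic, and after passing to this quotient we may assume $B_k=0$.

By Lemma 1, $D_k\subseteq a+A_1$ for an abelian subvariety $A_1$. If $Z\subseteq a+A_1$, then $A=A_1$. Otherwise $D_k$ is a component of $Z\cap(a+A_1)$. The identity component of $A_1\cap B$ then stabilizes $D_k$, so it is zero. The addition map $D_k\times B\to Z$ is consequently finite and surjective. Hence $\dim B=1$, so $B$ is algebraic, and so is $A=A_1+B$. ∎

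*Proof of Theorem 4.* We prove the following for a constructible sheaf $\mathcal G$ whose support has dimension at most $s$.

$(*)$ *Outside a thin set, $H^k(A,\mathcal G\otimes\chi)$ vanishes for $k>s$, and the Euler characteristic of $\mathcal G\otimes\chi$ is constant.*

We use induction on $s$. If $\mathcal G'\subseteq\mathcal G$ and the quotient is supported in dimension less than $s$, the long exact sequence shows that $(*)$ for $\mathcal G$ is equivalent to $(*)$ for $\mathcal G'$. We may thus assume that $\mathcal G$ is the extension by zero of a local system $\mathbb V$ on a smooth dense Zariski open subset $U$ of an irreducible $Z$ of dimension $s$.

If $Z$ lies in a translate of an abelian subvariety, the vanishing is the algebraic case of the theorem. The Euler characteristic is constant because, on a complex variety, it depends only on the dimensions of the stalks.

Otherwise, let $D$ be the union of the codimension one components of $Z\setminus U$. By purity, we may enlarge $U$ to $Z^{\rm sm}\setminus D$. By Lemma 2, this set is stable under a nonzero abeloid subvariety $B$. The map $q:U\to U/B$ is smooth and proper with connected base, so the sheaves $R^bq_*(\mathbb V\otimes\chi)$ are local systems. On a fixed fiber, $\mathbb V$ is a successive extension of characters $\psi_1,\dots,\psi_t$ of the abelian group $\pi_1(B)$. For $\chi$ outside $\bigcup\Gamma(B,\psi_l^{-1})$, the cohomology of that fiber vanishes, and hence all the direct images vanish. Proper base change for $A\to A/B$ gives $R\Gamma(A,\mathcal G\otimes\chi)=0$. This proves $(*)$, and (a) follows from the hypercohomology spectral sequence.

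For (b), use induction on $\dim A$, the case $A=0$ being trivial. The perverse cohomology sheaves $\mathcal P^k$ of $\mathcal F$ and their duals satisfy (a) with $c=0$. By duality, $\mathcal P^k\otimes\chi$ has cohomology only in degree zero outside a thin set. There $h^k(\mathcal F,\chi)$ is the Euler characteristic of $\mathcal P^k\otimes\chi$. By $(*)$, it equals a constant $c_k$ outside a larger thin set.

If $m\le c_k$, then $\Sigma_m^k(\mathcal F)=\operatorname{Ch}(A)$, since this locus is closed and dense in each polydisc. If $m>c_k$, it lies in finitely many cosets $\chi_0\operatorname{Ch}(A/B)$ with $B\ne0$. Its intersection with such a coset is $\chi_0\,\Sigma_m^k(Rq_*(\mathcal F\otimes\chi_0))$, where $q:A\to A/B$ is the projection. The induction hypothesis applies to this set. ∎

We next locate the components by means of the Galois action. Weights were used to find torsion characters by Esnault and Kerz [EK]; see also [Li] for mixed weights. In our situation the lattice $\Lambda$ has weight zero, and it accounts for the failure of torsion.

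*Proof of Theorem 3.* (a) The proof of Theorem 1 gives $W=\alpha^{-1}(\Gamma(B,\psi))$, where $\Gamma(B,\psi)$ is a maximal linear subset of $\Sigma^k_M(Rf_*E)$. The Galois group of $K$ acts on characters through its action on $\pi_1(A)$. It preserves $\Sigma^k_M(Rf_*E)$, since $f$ is defined over $K$, and so it permutes the maximal linear subsets. After enlarging $K$, it preserves $\pi_1(B)$ and fixes $\psi$. Thus $\log\psi:V_pB\to E$ is an invariant linear map on the rational Tate module.

Consider the exact sequence
$$0\to V_pG\to V_pA\to\Lambda\otimes\mathbb Q_p\to0.$$
The representation $V_pG$ is an extension of $V_pA_0$ by copies of $\mathbb Q_p(1)$. The representation $V_pA_0$ is crystalline, and its Frobenius eigenvalues are Weil numbers of nonzero weight, coming from the reduction of $A_0$. So $V_pG$ has no trivial subquotient, and $\log\psi$ vanishes on $V_pB\cap V_pG$.

It follows that $\log\psi$ is induced by a linear map $\Lambda\otimes\mathbb Q_p\to E$. This map equals $\log\mu$ for some $\mu:\Lambda\to\overline{\mathbb Z}_p^{\,*}$, because the logarithm is surjective. The character $\psi\mu^{-1}$ of $\pi_1(B)$ has finite order. It extends to a character $\tau$ of $\pi_1(A)$ of finite order, since $\pi_1(B)$ is a direct summand. Then $\alpha^{-1}(\tau\mu)$ is a special point of $W$.

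(b) We first construct an abeloid surface with an automorphism that acts on its $2$-form with infinite order. Let $\mathcal E$ be an elliptic curve over $\mathcal O_K$ with complex multiplication by the integers of an imaginary quadratic field in which $p$ is inert. Then $\mathbb Z_{p^2}$ acts on $H=\mathcal E[p^\infty]$, and it acts on the Lie algebra through an embedding in $\mathcal O_K$. The reduction $\mathcal E_0$ is supersingular. Put $H_0=\mathcal E_0[p^\infty]$. For $K$ large, $\operatorname{End}(H_0^2)\otimes\mathbb Q$ is a central simple algebra over $\mathbb Q_p$.

Let $\mathfrak o$ be the ring of integers of a real quadratic field in which $p$ is inert. It acts on $H_0^2$ in two ways: through an embedding $\mathfrak o\subset M_2(\mathbb Z)$, and diagonally through $\mathfrak o\subset\mathbb Z_{p^2}$. By the Skolem–Noether theorem, some isogeny $\rho:H_0^2\to H_0^2$ carries the first action to the second. The first action comes from $\mathcal E_0^2$ and preserves $\ker\rho$. So $\mathfrak o$ acts on $F_0=\mathcal E_0^2/\ker\rho$, whose $p$-divisible group is $H_0^2$ with the diagonal action.

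By the Serre–Tate theorem, the lifting $H^2$ defines a formal abelian scheme lifting $F_0$ together with its $\mathfrak o$-action. Let $F$ be its generic fiber. The ring $\mathfrak o$ acts on $\operatorname{Lie}F$ by scalars, so a unit $\epsilon$ of infinite order multiplies the invariant $2$-form by $\epsilon^2$.

Since $\Lambda\neq0$, we can let it act on $F$ through a surjection $\Lambda\to\epsilon^{\mathbb Z}$. Put $X=(G\times F)/\Lambda$. The map $f:X\to A$ is locally a product with fiber $F$, so it is smooth and proper. Descending the invariant top form on $G\times F$ gives $\omega_X\cong f^*L_\mu$, with $\mu$ of infinite order. The bundle $L_\mu$ has infinite order too, because $\alpha(L_\mu)=\mu$. Now $f_*\mathcal O_X=\mathcal O_A$, and a nontrivial $L\in\hat A$ has no sections, by the Proposition. Hence $S_1^{n0}=\{L_\mu^{-1}\}$. ∎

The last step is modeled on the non-Kähler torus bundles in [U, §15], and it has the same consequence.

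**Corollary.** *Iitaka's inequality $\kappa(X)\ge\kappa(F)+\kappa(A)$ fails for a smooth proper family $X\to A$ of abeloid surfaces $F$ over a Tate curve.*

*Proof.* In the example, $F$ and $A$ have trivial canonical bundles, while $H^0(X,\omega_X^r)=H^0(A,L_\mu^r)=0$ for all $r>0$. ∎

Special points also allow us to prove the second theorem. At such a point Hodge–Tate weights are available, and a class of weight $i$ must vanish on every subvariety of dimension less than $i$.

*Proof of Theorem 2.* Put $g=f_W$. Each fiber of $g$ is mapped by $f$ into a coset of $B$. Thus $X_r(g)\subseteq X_{r'}(f)$ with $r'=\max(r-\dim B,0)$, which gives the second inequality.

For the first, enlarge $K$ so that $W$ is defined over it. Then so are $\widehat{A/B}=W-W$, its dual, and $g$. Let $r_0$ be the least integer with $\dim X_{r_0}(g)<i$, the empty set having negative dimension. Put $Y=X_{r_0}(g)$ and $U=X\setminus Y$. We claim that
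$$H_c^{i+j}(U,\alpha(L))\ne0\quad\text{for every special }L\in W.\tag{1}$$

Put $\chi=\alpha(L)$, and take $K$ as in the Proposition. Let $Z$ be any proper rigid space over $K$ of dimension less than $i$, with a map to $A$. Then $H^k(Z,\chi)\otimes_EC$ is a successive extension of representations $C(-a)$ with $a<i$. For smooth $Z$ this is the Proposition. In general, choose a resolution $\tilde Z\to Z$ [T] that is an isomorphism off a nowhere dense closed subset $Z'$, with nowhere dense preimage $\tilde Z'$. The assertion follows by induction on the dimension from the exact sequence
$$H^{k-1}(\tilde Z',\chi)\to H^k(Z,\chi)\to H^k(\tilde Z,\chi)\oplus H^k(Z',\chi).$$

Since $L\in S^{ij}_m$, the representation $H^{i+j}(X,\chi)\otimes_EC$ contains a copy of $C(-i)$. By Tate's theorem, $C(-i)\not\cong C(-a)$ for $a<i$. This copy therefore restricts to zero on $Y$, which proves (1).

Fix a special point $L_0\in W$, using Theorem 3(a). Let $\mathcal F$ be the derived direct image under $g$ of the extension by zero of $\alpha(L_0)|_U$. The stalk of $\mathcal H^b(\mathcal F)$ at $y$ vanishes unless $g^{-1}(y)\cap U$ has dimension at least $r=\lceil b/2\rceil$. So this sheaf is zero if $r\ge r_0$. If $r<r_0$, it is supported on $g(X_r(g))$, whose dimension is at most
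$$\dim X_r(g)-r\le n+\delta_i(g)-2r\le n+\delta_i(g)-b.$$
By Theorem 4(a), $h^k(\mathcal F,\tau)=0$ for $k>n+\delta_i(g)$ and $\tau$ outside a thin subset of $\operatorname{Ch}(A/B)$. On the other hand, (1) gives $h^{i+j}(\mathcal F,\tau)\ne0$ for every torsion character $\tau$ of $\pi_1(A/B)$. These do not form a thin set, so $i+j\le n+\delta_i(g)$. ∎

Although Iitaka's inequality fails, the surjectivity theorem of Kawamata [Ka] survives. Recall that Kodaira dimension zero means that the plurigenera are at most one and are not all zero.

**Theorem 5.** *If $X$ has Kodaira dimension zero, then $f(X)$ is a translate of an abeloid subvariety. In particular, the Albanese map of $X$ is surjective.*

With Theorems 1 and 2 in hand, we can follow the method of Ein and Lazarsfeld [EL], in the form given in [Pa]. We also need Kollár's vanishing theorem [Ko], for which the argument of [EV] applies.

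**Lemma 3.** *Let $h:Z\to V$ map a smooth proper rigid space over $C$ to a projective variety, and let $M$ be ample on $V$. Then $H^a(V,R^bh_*\omega_Z\otimes M)=0$ for $a>0$ and all $b$.*

*Proof.* Use induction on $\dim Z$. Choose $N\ge2$ so that $M^N$ is very ample and the assertion holds with $M^{N+1}$ in place of $M$. A general member of $|M^N|$ contains no associated subvariety of any $R^bh_*\omega_Z$. Its pullback $D$ is smooth, by generic smoothness [BH]. Adjunction gives exact sequences
$$0\to R^bh_*\omega_Z\otimes M\to R^bh_*\omega_Z\otimes M^{N+1}\to R^bh_*\omega_D\otimes M\to0,$$
so the assertion holds for $a\ge2$. The Leray spectral sequence then embeds the group with $a=1$ in the kernel of
$$H^{b+1}(Z,\omega_Z\otimes h^*M)\to H^{b+1}(Z,\omega_Z\otimes h^*M(D)).$$
By Serre duality, it suffices to show that $H^k(Z,h^*M^{-1}(-D))\to H^k(Z,h^*M^{-1})$ is onto for all $k$.

The complex $\Omega^\bullet_Z(\log D)\otimes h^*M^{-1}$ is a summand of the direct image of the de Rham complex of the $N$-fold cyclic cover branched along $D$. By Hodge–de Rham degeneration [BMS, Theorem 13.3], its hypercohomology maps onto $H^k(Z,h^*M^{-1})$. Its residue along $D$ is $1/N\neq0$, so the inclusion of its twist by $\mathcal O(-D)$ is a quasi-isomorphism. The surjection therefore factors through $H^k(Z,h^*M^{-1}(-D))$. ∎

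*Proof of Theorem 5.* We first use Fujita's covering trick to make every plurigenus equal to one. Let $s$ be a nonzero section of $\omega_X^r$, with divisor $D$. Let $X'$ be a resolution, étale over $X\setminus D$, of a component of the space of $r$th roots of $s$. The root gives a section $s'$ of $\omega_{X'}$ whose zeros lie over $D$. Any pluricanonical form on $X'$ is a power of $s'$ times a meromorphic function $\phi$ with poles over $D$. The characteristic polynomial of $\phi$ over $X$ has coefficients with poles in $D$. These are constant because $\kappa(X)=0$, so $\phi$ is constant. We may thus replace $X$ by $X'$.

We may also assume that $f(X)$ contains $0$ and generates $A$. After dividing by the identity component of its stabilizer, Lemma 1 shows that $A$ is an abelian variety. It suffices to prove that $f$ is onto in this case.

The generic vanishing corollary with $j=0$ shows that $S_1^{00}$ is finite, so $f^*:\hat A\to\operatorname{Pic}(X)$ has finite kernel. Let $W$ be a component of $S_1^{n0}$ through $0$. It is a subgroup by Theorem 1. For $L\in W$, nonzero sections of $\omega_X\otimes f^*L$ and $\omega_X\otimes f^*L^{-1}$ have divisors adding up to the unique bicanonical divisor. There are only finitely many possibilities for $f^*L$, and hence $W=\{0\}$.

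By Lemma 3, applied to étale covers of $X$, we have $H^a(A',\varphi^*f_*\omega_X\otimes M)=0$ for $a>0$, every isogeny $\varphi:A'\to A$, and every ample $M$. By Hacon's criterion [Hac], this implies that $f_*\omega_X$ is a GV-sheaf. For such a sheaf, a component of codimension $c$ of the locus of twists with $H^0\ne0$ is also a component of the locus with $H^c\neq0$ [Pa, Lemma 1.8]. Since $0$ is isolated in the first locus, $H^{\dim A}(A,f_*\omega_X)\ne0$. The support of $f_*\omega_X$ is therefore all of $A$. ∎
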